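\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Arg}{Arg}

\title[DNLS on a nonzero background]{Global Well-Posedness and Stability of Multi-Solitons in $L^2$ for the Derivative Nonlinear Schr\"odinger Equation on a Nonzero Background}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the derivative nonlinear Schr\"odinger equation on a nonzero constant background, normalized to $1$. We prove global well-posedness for arbitrary data in the critical space $1+L^2(\R)$. Every multi-soliton made of dark solitons, bright solitons and breathers with distinct eigenvalues is shown to be orbitally stable in $L^2$, with a linear bound. We also study all solutions, large or small, in the sector $1<x/t<3$ where the dark and bright solitons travel. They tend to the background in $L^2$ away from a discrete set of rays, and they resolve into solitons when the corresponding eigenvalues are simple. In particular, dark and bright multi-solitons are asymptotically stable under $L^2$ perturbations.
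\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the derivative nonlinear Schr\"odinger (DNLS) equation
\begin{equation}\label{DNLS}
iq_t+q_{xx}+i(|q|^2q)_x=0
\end{equation}
with a nonzero value at spatial infinity. In the theory of Alfv\'en waves, decaying solutions describe propagation exactly along the ambient magnetic field. For oblique propagation, $q$ tends to a nonzero constant \cite{Mj}. By a phase rotation and the scaling $q\mapsto\sqrt\lambda\,q(\lambda^2t,\lambda x)$ we take this constant to be $1$, and we write $q=1+w$.

Both $q$ and $|q|^2$ are conserved densities, so $\|q-1\|_{L^2}$ is conserved. The $L^2$ distance to the background is also unchanged by scaling. Thus $1+L^2(\R)$ is the critical space.

The background carries travelling waves that are absent in the decaying case. For $0<\vartheta<\pi/2$ and $v=2-\cos2\vartheta$, these are the bright ($+$) and dark ($-$) solitons
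\begin{equation}\label{sol}
q(t,x)=1-\frac{2\cos^2\vartheta}{1\pm i\sinh\big((x-vt)\sin2\vartheta+i\vartheta\big)}.
\end{equation}
Their speeds fill $(1,3)$, which is exactly the interval missed by the group velocities of the linearized equation. There are also breathers, and nonlinear superpositions of all of these.

\medskip
\noindent{\bf Global existence and main results.}
Stability in $L^2$ presupposes a flow on $1+L^2$, and our first result provides it.

\begin{theorem}\label{T1}
For every $q_0\in1+\mathcal S(\R)$, equation \eqref{DNLS} has a unique solution in $C(\R;1+\mathcal S)$ with $q(0)=q_0$. The solution map extends uniquely to a jointly continuous flow $\R\times(1+L^2)\to1+L^2$, which preserves $\|q-1\|_{L^2}$.
\end{theorem}

As in \cite{HKNV}, a solution with $L^2$ data means an orbit of this flow.

To each $q\in1+L^2$, Section \ref{S2} attaches a conserved holomorphic function $a(s;q)$ on the strip $\Sigma=\{0<\im s<\pi/2\}$. Its zeros with $\re s\ge0$ are the \emph{eigenvalues} of $q$. The \emph{velocity} of $s=\alpha+i\beta$ is
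\[
v(s)=2-\frac{\cosh4\alpha}{\cosh2\alpha}\cos2\beta .
\]
An eigenvalue $i\vartheta$ in the \emph{gap} $i(0,\pi/2)$ corresponds to a soliton \eqref{sol}. An eigenvalue with $\re s>0$ corresponds to a breather.

For distinct $s_1,\dots,s_N\in\Sigma$ with $\re s_j\ge0$, let $\M(s_1,\dots,s_N)$ be the set of $N$-solitons with these eigenvalues. It is obtained from $q=1$ by $N$ B\"acklund transformations, each with a position $y_j$ and a phase or sign $\omega_j$; see \eqref{defM}. For $N=0$ it is $\{1\}$.

\begin{theorem}\label{T2}
Let $p\in\M=\M(s_1,\dots,s_N)$. There are $\delta_0,C>0$ such that every solution with $\|q(0)-p\|_{L^2}\le\delta_0$ satisfies
\[
\sup_{t\in\R}\ \inf_{p'\in\M}\|q(t)-p'\|_{L^2}\le C\|q(0)-p\|_{L^2}.
\]
\end{theorem}

The next result needs no smallness, smoothness or weights.

\begin{theorem}\label{T3}
Let $q_0\in1+L^2$, $1<c_1<c_2<3$ and $I_t=[c_1t,c_2t]$. Then $q_0$ has finitely many eigenvalues $s_1,\dots,s_N$ with velocity in $[c_1,c_2]$. Suppose that they are simple and that $v(s_j)\ne c_1,c_2$; this is no condition if $N=0$. Then there are $p(t)\in\M(s_1,\dots,s_N)$, with positions $y_j(t)=v(s_j)t+o(t)$, such that
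\[
\lim_{t\to+\infty}\|q(t)-p(t)\|_{L^2(I_t)}=0 .
\]
\end{theorem}

If the velocities are distinct, we may apply the theorem to sectors that each contain one of them. Then $q(t)-1$ is asymptotically a sum of single solitons and breathers on $I_t$.

\begin{corollary}\label{C4}
Let $p\in\M(s_1,\dots,s_N)$ with $1<c_1<v(s_j)<c_2<3$ for all $j$. If $\delta=\|q(0)-p\|_{L^2}$ is small enough, then the conclusion of Theorem \ref{T3} holds with $N$ eigenvalues $s_j'=s_j+O(\delta)$.
\end{corollary}

The corollary applies to every multi-soliton made of dark and bright solitons.

\begin{remark}
We do not treat the stability of algebraic solitons or of multi-solitons with repeated eigenvalues. Nor do we describe the asymptotics outside the sector $1<x/t<3$.
\end{remark}

\noindent{\bf Prior work and motivation.}
Merle and Vega \cite{MV} and Mizumachi and Pelinovsky \cite{MP} proved $L^2$ stability of solitons by transforming them to small solutions. Koch and Tataru \cite{KT} treated the multi-solitons of the cubic NLS equation. For \eqref{DNLS} with decaying data, Yang, Fan and Liu \cite{YFL} proved $L^2$ orbital stability of the 1-soliton by this method, and their paper is our starting point. Other results for decaying data include the $H^1$ stability of sums of solitons \cite{LW} and of the algebraic soliton \cite{SWY}, and soliton resolution for generic data in a weighted space \cite{JLPS}.

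The result of \cite{YFL} rests on the large-data theory of Bahouri and Perelman \cite{BP}, of Harrop-Griffiths, Killip and Vi\c san \cite{HKV}, and of these three authors with Ntekoume \cite{HKNV}. Global well-posedness on the circle was obtained recently in \cite{BP2}.

On a nonzero background, inverse scattering and the explicit solutions go back to \cite{KI,CL}. Local well-posedness for a gauge-equivalent equation is studied in \cite{Tin}. Long-time asymptotics for data in a weighted space are derived in \cite{YF}. As far as we know, neither a theory in $1+L^2$ nor a stability theorem in $L^2$ was available. A basic obstacle is that $\int\re w$ enters the Jost solutions at first order and is not controlled by $\|w\|_{L^2}$.

Our proof has four steps.
\begin{itemize}
\item Section \ref{S3} shows that the flow preserves $L^2$-equicontinuity. As in \cite{BP,HKV}, we read the mass from $\arg a$ at a frequency where the solution is small. We fix the branch of $\arg a$ by moving to the continuous spectrum, which avoids an induction on the number of zeros.
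\item Section \ref{S4} constructs the $L^2$ flow by applying Liouville's theorem to space-time transfer matrices, instead of using commuting flows. The model is the proof of the Borg--Marchenko theorem in \cite{Be}. See \cite{KWXZ} for a related use of Weyl functions to construct flows.
\item Section \ref{S5} removes and restores eigenvalues, following the scheme of \cite{MP,YFL}.
\item Section \ref{S6} proves decay between the solitons. It uses sum rules for pieces of the potential, in the spirit of \cite{KS}, which we also apply to segments in time.
\end{itemize}
Section \ref{S7} assembles the stability theorems.

\medskip
\noindent{\bf Notations.}
\begin{itemize}
\item $\|\cdot\|_p$ is the $L^p(\R)$ norm, $\hat w$ is the unitary Fourier transform, and $\sigma_3=\operatorname{diag}(1,-1)$.
\item A bounded subset of $L^2$ is \emph{equicontinuous} if $\int_{|\xi|>\kappa}|\hat w|^2\to0$ uniformly as $\kappa\to\infty$.
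\item $[\psi]$ is the line spanned by $\psi\in\C^2\setminus\{0\}$, and $\Arg$ is the principal argument.
\item For points $P,P'$ of the $(t,x)$-plane, $\Delta$ denotes the increment from $P$ to $P'$.
\item A \emph{sub-strip} is a set $\{\re s\ge0,\ \delta\le\im s\le\pi/2-\delta\}$ with $\delta>0$.
\end{itemize}

\section{Preliminaries}\label{S2}

Equation \eqref{DNLS} is the compatibility condition \cite{KN} of $\psi_x=X\psi$, $\psi_t=Y\psi$, where
\[
X=-iz^2\sigma_3+z\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},\qquad
Y=(2z^2-|q|^2)X+iz\begin{pmatrix}0&q_x\\ \bar q_x&0\end{pmatrix}.
\]
If $\psi$ is a solution at $z$, then $\sigma_3\psi$ is one at $-z$, and $(\bar\psi_2,-\bar\psi_1)^T$ is one at $\bar z$. The pair conserves $|\psi_1|^2+|\psi_2|^2$ for real $z$, and $|\psi_1|^2-|\psi_2|^2$ for imaginary $z$.

For $s\in\Sigma$ put
\[
z=\sinh s,\quad k=\sinh s\cosh s,\quad h=\tanh s,\quad \epsilon=-ie^{-s},\quad
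E=(e_-,e_+)=\begin{pmatrix}1&\epsilon\\ \epsilon&1\end{pmatrix}.
\]
For $q=1$ we have $Xe_\pm=\pm ike_\pm$ and $Y=(2z^2-1)X$. Moreover $\im k>0$ and
\begin{equation}\label{vel}
\im\big(k(2z^2-1)\big)=-v(s)\im k .
\end{equation}
The substitution $\psi=Eu$ turns the $x$-equation into
\begin{equation}\label{red}
u_1'=-i\varphi'u_1+fu_2,\qquad u_2'=i\varphi'u_2+gu_1,
\end{equation}
where
\[
\varphi=kx+h\int_0^x\re w,\qquad f=z(h\re w+i\im w),\qquad g=z(-h\re w+i\im w).
\]
We write $\kappa=e^{2\re s}$. On a sub-strip, $|z|^2$, $|k|$ and $\im k$ are comparable to $\kappa$, and $h=1+O(\kappa^{-1})$.

\begin{lemma}\label{jost}
For $w\in L^2$ and $s\in\Sigma$ there is a unique solution $(\psi_-,\psi_+)=E\mu e^{-i\varphi\sigma_3}$ of the $x$-equation such that the first column of $\mu$ tends to $(1,0)^T$ at $-\infty$ and the second tends to $(0,1)^T$ at $+\infty$. The entries $\mu_{12},\mu_{21}$ vanish at $\pm\infty$, and
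\[
a(s;q):=\det\mu=\mu_{11}(+\infty)=\mu_{22}(-\infty).
\]
The matrix $\mu$ is holomorphic in $s$, and $\mu(x,-\bar s)=\overline{\mu(x,s)}$. For $\|w\|_2\le M$:
\begin{itemize}
\item[(i)] $\|\mu\|_\infty$ is bounded uniformly on each sub-strip;
\item[(ii)] the map $(w,s)\mapsto(\mu,\mu_{12},\mu_{21})\in L^\infty\times L^2\times L^2$ is bounded and Lipschitz for $s$ in a compact set.
\end{itemize}
\end{lemma}

\begin{proof}
For $y<x$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{ker}
|e^{2i(\varphi(x)-\varphi(y))}|\le e^{|h|^2M^2/\im k}\,e^{-(x-y)\im k}.
\end{equation}
Let $Kg(x)=\int_{-\infty}^xe^{2i(\varphi(x)-\varphi(y))}g(y)\,dy$. On a sub-strip,
\begin{equation}\label{K}
\|Kg\|_\infty\lesssim\kappa^{-1/2}\|g\|_2,\qquad\|Kg\|_2\lesssim\kappa^{-1}\|g\|_2,
\end{equation}
and the same holds with the kernel replaced by its modulus. The first column of $\mu$ solves
\[
\mu_{21}=K(g\mu_{11}),\qquad \mu_{11}=1+\int_{-\infty}^xf\mu_{21}.
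\]
Since $\|f\|_2\|g\|_2\lesssim\kappa$, the $n$th term of this Volterra series is at most $C^n/n!$. The second column is treated in the same way.

The series is holomorphic in $s$. It is also holomorphic in $\re w$ and $\im w$, regarded as independent complex-valued functions, and it obeys the same bounds. So (ii) follows from Cauchy's estimates. Finally, replacing $s$ by $-\bar s$ conjugates the coefficients of \eqref{red}.
\end{proof}

The solution $\psi_\pm$ decays exponentially at $\pm\infty$, and by constancy of the Wronskian it is the only one that does, up to a factor. Thus $a(s)=0$ exactly when some nonzero solution decays at both ends. By \eqref{red}, any solution with $[\psi]\to[e_\pm]$ as $x\to\pm\infty$ decays there, and so is a multiple of $\psi_\pm$.

We measure the size of $w$ near the frequency $\kappa$ by
\[
\rho_\kappa(w)^2=\int\min(|\xi|/\kappa,\kappa/|\xi|)^{1/2}|\hat w(\xi)|^2\,d\xi .
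\]
On a bounded equicontinuous set, $\rho_\kappa\to0$ uniformly as $\kappa\to\infty$. By Fubini, and by Plancherel with Cauchy--Schwarz,
\begin{equation}\label{rho}
\int_0^\infty\rho_\kappa(w)^2\frac{d\kappa}\kappa\lesssim\|w\|_2^2,\qquad
\sup_{|I|\le1/\kappa}\Big|\int_Iw\Big|\lesssim\kappa^{-1/2}\rho_\kappa(w),
\end{equation}
where $I$ runs over intervals.

\begin{lemma}\label{high}
Let $\|w\|_2\le M$ and let $s$ lie in a fixed sub-strip. If $\rho_\kappa(w)$ is small enough, then $|\mu_{11}|$, $|\mu_{22}|$ and $|a|$ are bounded below. The logarithm $\Lambda$ of $a$ obtained by continuing $\log\mu_{11}$ from $x=-\infty$ satisfies
\[
\Lambda(s)=-\frac i2\int_{|\xi|\le\kappa}|\hat w|^2\,d\xi+O\big(\rho_\kappa(w)^2+\kappa^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $n_0=Kg$. Integrate by parts on intervals of length $1/\kappa$ and use \eqref{ker} and \eqref{rho}. This gives $\|n_0\|_\infty\lesssim\rho_\kappa$.

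As long as $\mu_{11}\ne0$, the ratio $n=\mu_{21}/\mu_{11}$ satisfies $n=n_0-K(fn^2)$ and $(\log\mu_{11})'=fn$. By \eqref{K} and continuity in $x$, we get $\|n\|_\infty\lesssim\rho_\kappa$ and $\|n-n_0\|_2\lesssim\kappa^{-1/2}\rho_\kappa^2$. Hence
\[
\log\mu_{11}(x)=\int_{-\infty}^xfn_0+O(\rho_\kappa^2),
\]
which is bounded. The entry $\mu_{22}$ is treated in the same way.

In $\int_\R fn_0$ we replace $h$ by $1$ and $\varphi$ by $kx$. The error is $O(\kappa^{-1/2})$, because $|\int_y^x\re w|\le M|x-y|^{1/2}$. By Plancherel, the result is $-iz^2\int|\hat w|^2(2k+\xi)^{-1}d\xi$. It remains to note that $z^2=hk$ and
\[
\Big|\frac{2k}{2k+\xi}-1_{|\xi|\le\kappa}\Big|\lesssim\min(|\xi|/\kappa,\kappa/|\xi|).\qedhere
\]
\end{proof}

We call a solution \emph{smooth} if $w$ is continuous in time with values in $\mathcal S$. The map $q\mapsto|q|^2q$ is a gradient on $\C=\R^2$, so its differential is symmetric. Therefore
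\[
\frac d{dt}\|w\|_{H^j}^2\le C_j(\|w\|_{H^2})\|w\|_{H^j}^2,\qquad j\ge2,
\]
and there are corresponding linear estimates for differences and for $x^l\partial_x^jw$. The energy method, as in \cite{TF}, gives a unique local smooth solution for Schwartz data. It continues as long as $\|w\|_{H^2}$ stays bounded.

For a smooth solution put
\[
\Theta=\int_{-\infty}^x\re w,\qquad m=\int_{-\infty}^x|w|^2,\qquad
\Omega=k\big(x+(2z^2-1)t\big)+h\Theta .
\]
Both $\Theta(t,+\infty)$ and $m(t,+\infty)$ are constant in time. We renormalize $(\psi_-,\psi_+)=E\mu e^{-i\Omega\sigma_3}$. Then $(\partial_t-Y)\psi_\pm$ solves the $x$-equation and is $o(|\psi_\pm|)$ at $\pm\infty$, so it vanishes. Hence $a$ is conserved.

Let $T(z)$ be the transfer matrix of the Lax pair from $P$ to $P'$. It is entire, $\det T=1$, $T(0)=I$ and $\log\|T\|=O(|z|^4)$ at infinity. Where $a\ne0$,
\begin{equation}\label{T}
T=E\,\mu(P')\,e^{-i\Delta\Omega\sigma_3}\,\mu(P)^{-1}E^{-1}.
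\end{equation}

Since $w\in L^1$, the Volterra series for a smooth solution converges on $\overline\Sigma\setminus\{i\pi/2\}$. There $\mu$ is continuous in $(t,x,s)$, up to $x=\pm\infty$ for its diagonal entries. As $\re s\to+\infty$ in $\overline\Sigma$,
\begin{equation}\label{asy}
\mu=\operatorname{diag}\big(e^{-im/2},\,e^{-i(\|w\|_2^2-m)/2}\big)+O(|z|^{-1}),
\end{equation}
uniformly in $x$ and locally uniformly in $t$. To see this, put $\mu_{21}=\frac{ig}{2k}\mu_{11}+\nu/z$. Then
\[
\mu_{11}'=\frac{ifg}{2k}\mu_{11}+\frac fz\nu,\qquad \nu'=2ik\nu+r_1\nu+r_2\mu_{11},
\]
and all the coefficients except $2ik$ are bounded in $\mathcal S$. So $\mu_{11}$ and $\nu$ are bounded, and one integration by parts gives $\nu=O(|k|^{-1})$. The second column is similar.

\section{Equicontinuity and global smooth solutions}\label{S3}

\begin{lemma}\label{noeig}
Let $\|w\|_2\le M$. Suppose that
\[
\eta:=\kappa^{-1/2}+\kappa^{1/2}\sup_{|I|\le1/\kappa}\Big|\int_Iw\Big|
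\]
is small enough in terms of $M$. Then $a(s)\ne0$ for $e^{2\re s}=\kappa$ and $\pi/4\le\im s<\pi/2$.
\end{lemma}

\begin{proof}
Suppose that $\psi$ decays at both ends. We have $\re z>0$ and
\[
(|\psi_1|^2-|\psi_2|^2)'=4\re z\,\big(\im z\,|\psi|^2+\re(q\bar\psi_1\psi_2)\big).
\]
Hence $\im z\int|\psi|^2\le|\int q\bar\psi_1\psi_2|$.

On an interval $I$ of length $1/\kappa$ we have $\int_I\|X\|\le C(M)$. So $|\psi|$ is comparable to a constant on $I$, and $\int_I|\psi'|\lesssim\sup_I|\psi|$. Integration by parts gives
\[
\Big|\int_Iq\bar\psi_1\psi_2\Big|\lesssim\eta\,\kappa^{1/2}\int_I|\psi|^2 .
\]
Summing over $I$ and using $\im z\gtrsim\kappa^{1/2}$, we find $\psi=0$.
\end{proof}

\begin{proposition}\label{equi}
Let $\mathcal K\subset\mathcal S$ be bounded and equicontinuous in $L^2$. The smooth solutions with $w(0)\in\mathcal K$ are global. The set of all their values $w(t)$ is bounded and equicontinuous in $L^2$.
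\end{proposition}

\begin{proof}
Let $\eta>0$ be small. Choose $\kappa_0\ge\eta^{-4}$ so that $\rho_\kappa(w(0))\le\eta$ and $\int_{|\xi|>\kappa}|\hat w(0)|^2\le\eta^2$ for all $\kappa\ge\kappa_0$ and $w(0)\in\mathcal K$. By \eqref{rho}, there is $\kappa_1=\kappa_1(\mathcal K,\eta)$ with the following property: for each time $t$ of existence, some $\kappa\in[\kappa_0,\kappa_1]$ has $\rho_\kappa(w(t))\le\eta$.

Fix such $t$ and $\kappa$, and let $V$ be the segment $\{e^{2\re s}=\kappa,\ \pi/4\le\im s\le\pi/2\}$. We claim that at times $0$ and $t$, $\mu_{11}(x,s)\ne0$ for all $x\le+\infty$ and $s\in V$.

The number $\mu_{11}(x,s)$ is the function $a$ of the truncated potential $1+w1_{(-\infty,x)}$. By \eqref{rho}, Lemma \ref{noeig} applies to this potential. This proves the claim except at the upper endpoint $s_*$ of $V$. At $s_*$, the function $\varphi$ is real and $g=\bar f$. So $|\mu_{11}|^2-|\mu_{21}|^2=1$ there, at all times.

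Let $\Lambda_\tau(s)$ be the logarithm of $a$ obtained by continuation in $x$ at time $\tau$. Then $\Lambda_0$ and $\Lambda_t$ are continuous on $V$, and $\Lambda_\tau(s_*)$ is continuous in $\tau$. Since $a$ is conserved, $\Lambda_t(s_*)=\Lambda_0(s_*)$, and therefore $\Lambda_t=\Lambda_0$ on $V$. At the lower endpoint, Lemma \ref{high} and conservation of $\|w\|_2$ give
\[
\int_{|\xi|>\kappa_1}|\hat w(t)|^2\le\int_{|\xi|>\kappa}|\hat w(t)|^2\lesssim\eta^2 .
\]
This proves equicontinuity.

To prove global existence, recall that \eqref{DNLS} has local conservation laws with densities $|\partial_x^jq|^2+R_j$ for $j=1,2$; see \cite{KN,BP}. Here $R_j$ is a polynomial in $q,\bar q$ and their derivatives, and all its terms have degree at least $4$. It is homogeneous of weight $2j+1$ when $q$ has weight $\frac12$ and $\partial_x$ has weight $1$.

Subtract from each density its value at $q=1$ and its part linear in $w$, whose integral is conserved. We obtain conserved quantities $H_1,H_2$ with
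\begin{gather*}
\big|H_1-\|w_x\|_2^2\big|\lesssim\int(|w|+|w|^3)|w_x|+|w|^2+|w|^6,\\
\big|H_2-\|w_{xx}\|_2^2\big|\le C(\|w\|_{H^1})(1+\|w_{xx}\|_2).
\end{gather*}
Equicontinuity and the Gagliardo--Nirenberg inequality give $\|w\|_6^6\le\eta\|w_x\|_2^2+C_\eta$ for every $\eta>0$. Hence $w$ is bounded in $H^1$, and then in $H^2$.
\end{proof}

\section{From smooth solutions to $L^2$ solutions}\label{S4}

Let $L_R$ be the union of the sixteen rays $\{|z|\ge R,\ \arg z=(2j+1)\pi/16\}$.

\begin{lemma}\label{PL}
Let $T$ be an entire matrix function with $\det T=1$ and $\log\|T\|=O(|z|^4)$ at infinity. If $\log\|T\|\le A+B|z|^4$ on $L_R$, where $A,B\ge0$, then
\[
\log\|T(z)\|\le C_0\big(A+B(R^4+|z|^4)\big)\quad\text{on }\C,
\]
with an absolute constant $C_0$.
\end{lemma}

\begin{proof}
The function $u=\log\|T\|$ is subharmonic and nonnegative. Let $U=\max_{|z|\le R}u$. In the sector $\{|z|>R,\ |\arg z|<\pi/16\}$, the Phragm\'en--Lindel\"of principle gives
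\[
u\le A+\sqrt2\,B\re z^4+\sqrt2\,U\re(R/z)^4 .
\]
The same holds in the other sectors after a rotation. On $|z|=2R$ this gives $u\le A+23BR^4+U/2$. By the maximum principle, $U\le2A+46BR^4$, and the claim follows.
\end{proof}

\begin{proposition}\label{bound}
For the solutions in Proposition \ref{equi} and all points $P,P'$,
\[
|\Delta\Theta|\le Cd,\qquad\log\|T(z)\|\le Cd\,(1+|z|^4),
\]
where $d=1+|\Delta t|+|\Delta x|$ and $C$ depends only on $\mathcal K$.
\end{proposition}

\begin{proof}
By symmetry, it suffices to estimate $T$ on the rays in the first quadrant. For large $|z|$ these correspond to points $s$ of a sub-strip. By Proposition \ref{equi} and Lemmas \ref{jost} and \ref{high}, there is $R_0$ such that $\mu^{\pm1}$ and $E^{\pm1}$ are uniformly bounded on these rays for $|z|\ge R_0$. Thus \eqref{T} gives
\[
\log\|T\|=|\im\Delta\Omega|+O(1)=|\im h|\,|\Delta\Theta|+O(d|z|^4).
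\]
Since $h=1-\frac1{2z^2}+O(|z|^{-4})$, we may assume that $|\im h|$ is comparable to $|z|^{-2}$ on these rays.

Apply Lemma \ref{PL} with any $R\ge R_0$, and evaluate at a point of $L_{R_0}$ with $|z|=R_0$. We find
\[
R_0^{-2}|\Delta\Theta|\le CR^{-2}|\Delta\Theta|+CdR^4 ,
\]
with $C$ independent of $R$. A large $R$ gives the first bound. Lemma \ref{PL} then gives the second.
\end{proof}

\begin{proposition}\label{weak}
Let $q_n$ be smooth solutions whose data $w_n(0)$ are equicontinuous and converge weakly in $L^2$ to $w_0$. Let $t_n\to t$. Then $w_n(t_n)$ converges weakly to a limit $\Phi_tw_0$ that depends only on $t$ and $w_0$.
\end{proposition}

\begin{proof}
Let $T_n(x,z)$ be the transfer matrix from $(0,0)$ to $(t_n,x)$. By Proposition \ref{bound} and Montel's theorem, we may pass to a subsequence along which $w_n(t_n)\rightharpoonup w_*$ and $T_n(0,\cdot)$ converges locally uniformly.

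Solutions of the $x$-equation are bounded in $H^1_{\rm loc}$, so they converge locally uniformly when the potentials converge weakly. Hence $T_n(x,\cdot)\to T_*(x,\cdot)$ for every $x$, and $T_*$ solves the $x$-equation with potential $1+w_*$.

Let $\tilde w_*,\tilde T_*$ arise in the same way from another sequence with the same $w_0$ and $t$. We must show that $\tilde w_*=w_*$.

Fix $x$, and fix $z\in L_{R_0}$ in the first quadrant. Along a further subsequence, \eqref{T} gives
\[
T_*=E\mu_*\,e^{-i(k(x+(2z^2-1)t)+h\Theta_*)\sigma_3}\,\mu_0^{-1}E^{-1}.
\]
Here $\mu_0=\lim\mu_n(0,0)$, and $\mu_*^{\pm1}$, $\mu_0^{\pm1}$, $\Theta_*$ are bounded independently of $z$.

By Lemma \ref{jost} and \eqref{ker}, the Jost solutions of $q_n(0)$ decay uniformly in $n$ on their half-lines. So the columns of $E\mu_0$ are multiples of the values at $x=0$ of the Jost solutions of $1+w_0$. The same is true for $\tilde\mu_0$. Therefore $\tilde\mu_0^{-1}\mu_0$ is diagonal, and the exponentials of $k(x+(2z^2-1)t)$ cancel in $\tilde T_*T_*^{-1}$.

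By symmetry, the entire function $\tilde T_*T_*^{-1}$ is thus bounded on $L_{R_0}$. By Lemma \ref{PL} it is bounded on $\C$. So it equals its value $I$ at $z=0$. Hence $\tilde T_*=T_*$ for all $x$, and $\tilde w_*=w_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Global smooth solutions exist by Proposition \ref{equi}. Let $w_n(0)\in\mathcal S$ converge to $w_0$ in $L^2$, and let $t_n\to t$. Then $w_n(t_n)\rightharpoonup\Phi_tw_0$, so $\|\Phi_tw_0\|_2\le\|w_0\|_2$.

The sequence $w_n(t_n)$ is equicontinuous by Proposition \ref{equi}. Applying Proposition \ref{weak} to it, with times $-t_n$, gives $\Phi_{-t}\Phi_tw_0=w_0$ and $\|w_0\|_2\le\|\Phi_tw_0\|_2$. So the norms agree, and $w_n(t_n)\to\Phi_tw_0$ strongly.

Since the approximating data and times were arbitrary, $\Phi$ is the unique jointly continuous extension of the smooth flow. The group law passes to the limit.
\end{proof}

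By Lemma \ref{jost}, the extended flow conserves $a$. We shall also need the following improvement of Proposition \ref{bound}.

\begin{lemma}\label{sublin}
Let $q_n$ be smooth solutions whose data converge in $1+L^2$. For each $\eta>0$ there is $C_\eta$ such that $|\Delta\Theta|\le\eta d+C_\eta$ for all large $n$ and all $P,P'$.
\end{lemma}

\begin{proof}
By Lemma \ref{high}, the function $a$ of the limiting datum is not identically zero. Choose $\vartheta$ close to $\pi/2$ with $a(i\vartheta)\ne0$. At $s=i\vartheta$ the matrices $\mu^{\pm1}$ are bounded for large $n$, and $|z|\le1$, $h=i\tan\vartheta$. By \eqref{T} and Proposition \ref{bound},
\[
\tan\vartheta\,|\Delta\Theta|\le Cd+C_\vartheta,
\]
where $C$ does not depend on $\vartheta$.
\end{proof}

\section{From a perturbed multi-soliton to a small solution and back}\label{S5}

Let $s_1\in\Sigma$ with $\re s_1\ge0$, let $z_1=\sinh s_1$, and let $\psi\ne0$ solve the $x$-equation at $z_1$. We recall the B\"acklund transformation $(q,[\psi])\mapsto(\tilde q,[\tilde\psi])$ and its Darboux matrix $D$.

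If $s_1$ is in the gap, we require $|\psi_1|=|\psi_2|$. With $n=\psi_2/\psi_1$ we set
\[
\tilde q=2iz_1n-n^2q,\qquad
D=\begin{pmatrix}zn&-z_1\\ z_1&-z/n\end{pmatrix},\qquad
\tilde\psi=\begin{pmatrix}\psi_2\\ \psi_1\end{pmatrix}.
\]
If $\re s_1>0$, put $\gamma=z_1|\psi_1|^2+\bar z_1|\psi_2|^2$, $G=\bar\gamma/\gamma$ and $S=4\im(z_1^2)\psi_1\bar\psi_2/\gamma$. Then we set
\[
\tilde q=G^2q+GS,\qquad
D=\begin{pmatrix}z^2G-|z_1|^2&-izS/2\\-iz\bar S/2&z^2\bar G-|z_1|^2\end{pmatrix},\qquad
\tilde\psi=\begin{pmatrix}\bar\psi_2/\gamma\\-\bar\psi_1/\bar\gamma\end{pmatrix}.
\]

These are the one-fold and two-fold Darboux transformations of the Kaup--Newell system; see \cite{Im,XHW}, and \cite{HKV,YFL} for the second. We use the following standard facts, which are direct computations.
\begin{itemize}
\item $D$ maps solutions of the $x$-equation for $q$ to solutions for $\tilde q$. At $z=z_1$ its kernel is $[\psi]$ and its range is $[\tilde\psi]$.
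\item Transforming $\tilde q$ with $[\tilde\psi]$ gives back $(q,[\psi])$.
\item If $q$ solves \eqref{DNLS} and $\psi$ solves both Lax equations, then $\tilde q$ solves \eqref{DNLS}, and $D$ intertwines both equations.
\item In the two cases respectively, $n_x=z_1(\tilde q-\bar q)$ and $iS_x=2|z_1|^2(\tilde q-q)$.
\end{itemize}

If $[\psi]=[e_\pm(s_1)]$ at some point, then $[\tilde\psi]=[e_\mp(s_1)]$ there, and the value $q=1$ is mapped to $\tilde q=1$. Indeed, $n=\epsilon(s_1)^{\mp1}$ in the first case. In the second case $G=e^{\pm2i\beta}$ and $S=\mp2i\sin2\beta$, where $\beta=\im s_1$. Writing $\psi=E(s_1)u$, we therefore have
\begin{equation}\label{AB}
\tilde w=A(s_1,u)\,w+A_0(s_1,u),\qquad|A|=1,
\end{equation}
where $A,A_0$ are smooth for $u\ne0$, depend only on $[u]$, and $A_0=0$ when $u_1u_2=0$. In the gap, the condition $|\psi_1|=|\psi_2|$ says that $u$ can be taken real.

We use the transformation in two ways.

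\emph{Removal.} If $s_1$ is a simple eigenvalue of $q$, let $\mathcal R(q)$ be the transform with $\psi=\psi_-$.

\emph{Addition.} Let $a(s_1;r)\ne0$, $y\in\R$ and $|\omega|=1$, with $\omega=\pm1$ in the gap. Let $\B(r;s_1,y,\omega)$ be the transform of $r$ with
\begin{equation}\label{chi}
\chi=e^{i\varphi(y)}\psi_-+\omega e^{-i\varphi(y)}\psi_+ ,
\end{equation}
where $\psi_\pm$ are normalized as in Lemma \ref{jost}. Since $\im\varphi$ takes all real values, every admissible solution that is not a multiple of $\psi_-$ or $\psi_+$ is a multiple of some $\chi$.

\begin{lemma}\label{lip}
\textup{(i)} Let $\|r-1\|_2\le M$ and $|a(s_1;r)|\ge1/M$, with $s_1$ in a compact subset of the gap or of $\Sigma\cap\{\re s>0\}$. Then $\B(r;s_1,y,\omega)-1$ is bounded in $L^2$ and Lipschitz in $(r,s_1)$, uniformly in $(y,\omega)$. It is continuous in $(y,\omega)$.

\textup{(ii)} Near any $q_*\in1+L^2$ with a simple eigenvalue, this eigenvalue and $\mathcal R(q)\in1+L^2$ are Lipschitz functions of $q$.

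\textup{(iii)} Addition and removal are mutually inverse, and $a(s;q)=b_{s_1}(s)\,a(s;\mathcal R(q))$, where
\[
b_{s_1}(s)=\prod_{\sigma\in\{s_1,-\bar s_1\}}\frac{\sinh(\sigma-s)}{\sinh(\sigma+s)}\,e^{2ih\im\coth\sigma}.
\]
The product has one factor if $s_1$ is in the gap.
\end{lemma}

\begin{proof}
(i) For $x\ge y$ use \eqref{AB} with
\[
u=\mu\begin{pmatrix}1\\ \omega e^{2i(\varphi(x)-\varphi(y))}\end{pmatrix}.
\]
The determinant of $u$ and the second column of $\mu$ is $a$. So $|u|$ is bounded above and below. By Lemma \ref{jost} and \eqref{ker}, $u$ is Lipschitz in $(r,s_1)$ with values in $L^\infty(y,\infty)$, and $u_2$ is bounded and Lipschitz with values in $L^2(y,\infty)$. As $A_0$ vanishes for $u_2=0$, Taylor's formula gives
\[
|A_0(s_1,u)-A_0(s_1',u')|\lesssim|u_2-u_2'|+|u_2'|\,(|u-u'|+|s_1-s_1'|).
\]
This proves the bounds on $x\ge y$. The region $x\le y$ is symmetric. Continuity in $(y,\omega)$ follows by dominated convergence.

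(ii) The simple zero of $a$ persists and is Lipschitz in $q$, by Lemma \ref{jost}. If it lies in the gap, it stays there, because $a(-\bar s)=\overline{a(s)}$. Now argue as in (i), taking for $u$ the first column of $\mu$ on $x\le0$ and the second on $x\ge0$. These are bounded away from zero for $q_*$, hence for nearby $q$.

(iii) An eigenfunction has $[\psi]\to[e_\pm]$ as $x\to\pm\infty$, while $[\chi]\to[e_\mp]$. The transformation exchanges these two behaviours.

Suppose that $\psi$ is an eigenfunction, with $\tilde q\in1+L^2$. Then $D$ has limits $D_\pm$ at $\pm\infty$, and these commute with the free matrix $X$. So $D_\pm e_-(s)=d_\pm e_-(s)$. From the explicit values of $n$, $G$ and $S$ above,
\[
\frac{d_-}{d_+}=\prod_\sigma\frac{\sinh(\sigma-s)}{\sinh(\sigma+s)},\qquad
\int_\R\re(\tilde w-w)=-2\sum_\sigma\im\coth\sigma .
\]
Since $D\psi_-$ decays at $-\infty$, it is a multiple of the Jost solution of $\tilde q$. Comparing the two at $\pm\infty$ gives
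\[
a(s;\tilde q)=a(s;q)\,\frac{d_+}{d_-}\,e^{ih\int\re(\tilde w-w)} .
\]
This is the stated formula. It shows that addition creates a simple eigenvalue, and that $a(s_1;\mathcal R(q))\ne0$. So the two operations invert each other.
\end{proof}

The multi-solitons are now defined by $\M(\emptyset)=\{1\}$ and
\begin{equation}\label{defM}
\M(s_1,\dots,s_N)=\big\{\B(p;s_1,y_1,\omega_1):\ p\in\M(s_2,\dots,s_N),\ y_1,\ \omega_1\big\}.
\end{equation}
By Lemma \ref{lip}, this set is bounded in $1+L^2$, and on it $a=b_{s_1}\cdots b_{s_N}$. For $N=1$ and $s_1=i\vartheta$ we recover the translates of \eqref{sol}.

\begin{lemma}\label{evol}
Let $q(t)$ be a solution in $1+L^2$ with a simple eigenvalue $s_1$. Then $r(t)=\mathcal R(q(t))$ is a solution, and
\[
q(t)=\B(r(t);s_1,y(t),\omega(t)),\qquad y(t)=v(s_1)t+o(t).
\]
\end{lemma}

\begin{proof}
First let $q$ be smooth. Then $\psi_-$ solves both Lax equations. Its direction approaches $[e_\pm]$ rapidly, with all derivatives, as $x\to\pm\infty$. So $r$ is a smooth solution.

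The range of $D(z_1)$ is spanned by a solution of both Lax equations for $r$. This solution is a combination, with constant nonzero coefficients, of the time-dependent Jost solutions of $r$. Hence we may choose $y(t)$ so that $\im\Omega(t,y(t))$ is constant, where $\Omega$ belongs to $r$. By \eqref{vel},
\[
\im k\,\big(y(t)-y(0)-v(s_1)t\big)+\im h\,\Delta\Theta=0 .
\]

In general, approximate $q(0)$ by data in $1+\mathcal S$. By Theorem \ref{T1} and Lemma \ref{lip}(ii), the smooth solutions $r_n(t)$ converge to $\mathcal R(q(t))$, which is therefore a solution. The points $y_n(0)$ are bounded, because the limiting line $[\tilde\psi]$ is not a Jost direction of $r(0)$. Lemma \ref{sublin} gives
\[
|y_n(t)-v(s_{1,n})t|\le\eta|t|+C_\eta
\]
for every $\eta>0$ and large $n$. For fixed $t$ we pass to a limit of $(y_n(t),\omega_n(t))$, using Lemma \ref{lip}(i).
\end{proof}

\section{Decay between the solitons}\label{S6}

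For $1<c<3$, the curve $\Gamma_c=\{s\in\Sigma:\re s\ge0,\ v(s)=c\}$ is a graph over $\re s$. It starts in the gap, stays in a sub-strip and approaches $\im s=\pi/4$. We orient it towards infinity. Below it $v<c$, and above it $v>c$. By Lemma \ref{high}, each $q_0\in1+L^2$ has finitely many eigenvalues in a sub-strip, and so finitely many between two such curves.

\begin{proposition}\label{decay}
If $q_0\in1+L^2$ has no eigenvalue with velocity in $[c_1,c_2]\subset(1,3)$, then $\|q(t)-1\|_{L^2(I_t)}\to0$ as $t\to+\infty$.
\end{proposition}

We prepare the proof with a sum rule for smooth solutions. Let $\psi^P$ and $\chi^{P'}$ be the solutions of the Lax pair with
\[
\psi^P(P)=e^{-i\Omega(P)}e_-,\qquad\chi^{P'}(P')=e^{i\Omega(P')}e_+ ,
\]
and define
\[
F_{P,P'}=\frac{\det(\psi^P,\chi^{P'})}{1-\epsilon^2}=e^{i\Delta\Omega}(E^{-1}TE)_{11}.
\]
We also allow the limits $\psi^{-\infty}=\psi_-$ and $\chi^{+\infty}=\psi_+$. These give $F_{-\infty,P'}=\mu_{11}(P')$, $F_{P,+\infty}=\mu_{22}(P)$ and $F_{-\infty,+\infty}=a$. By \eqref{T},
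\begin{equation}\label{pl}
aF_{P,P'}=\mu_{11}(P')\mu_{22}(P)(1-\varrho),\qquad
\varrho=e^{2i\Delta\Omega}\frac{\mu_{12}(P')\mu_{21}(P)}{\mu_{11}(P')\mu_{22}(P)}.
\end{equation}

For finite $P,P'$, the function $F=F_{P,P'}$ has the following properties.
\begin{itemize}
\item[(a)] It is holomorphic near each point of $\overline\Sigma\setminus\{i\pi/2\}$, and it is real in the gap.
\item[(b)] $|F|\le1$ on the lower edge $\im s=0$, and $|F|\ge1$ on the upper edge $\im s=\pi/2$. Indeed, $\Omega$ is real on the edges, and $E^{-1}TE$ lies in $SU(2)$ and $SU(1,1)$ respectively.
\item[(c)] $F=1+O(s^2)$ at $s=0$. This follows from \eqref{pl}, since $f,g=O(s)$ in $L^1$.
\item[(d)] $F=e^{-i\Delta m/2}+O(|z|^{-1})$ as $\re s\to+\infty$, on any part of $\overline\Sigma$ where $\im\Delta\Omega$ is bounded below. This follows from \eqref{asy} and \eqref{pl}.
\end{itemize}

In the gap and on the upper edge with $\re s>0$, $z$ is imaginary and $|\epsilon|\le1$. There $\psi=\psi^P$ and $\chi=\chi^{P'}$ satisfy $|\psi_1|\ge|\psi_2|$ and $|\chi_2|\ge|\chi_1|$ on the whole plane. So $\psi_1$ and $\chi_2$ have continuous arguments, which we normalize to be $-\re\Omega(P)$ at $P$ and $\re\Omega(P')$ at $P'$. Where $F\ne0$, put
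\begin{equation}\label{true}
\theta_F=\arg\psi_1+\arg\chi_2+\Arg\Big(1-\frac{\psi_2\chi_1}{\psi_1\chi_2}\Big)-\Arg(1-\epsilon^2).
\end{equation}
The third term lies in $(-\pi/2,\pi/2)$. The sum is an argument of $F$, so by continuity it does not depend on the point of the plane at which it is evaluated. It is continuous in $(P,P',s)$ away from the zeros of $F$, and it vanishes for $P=P'$. In the gap, the definition extends by continuity to infinite $P$ and $P'$.

Moving $P'$ away from $P$ and using (d), we see that $\theta_F\to-\Delta m/2$ at infinity along the upper edge. In the gap $\theta_F\in\pi\mathbb Z$. There it vanishes near $s=0$, and it jumps by at most $\pi$ at each zero of $F$.

Let $\ell(s)=s-\coth s$. Then $\ell'=\coth^2s\ge0$ on both edges, $\im\ell>0$ in $\Sigma$, and $\im\ell\ge\pi/2$ in the gap. If $F$ has no zero on $\Gamma_c$, and $s_c$ is the initial point of $\Gamma_c$, define
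\[
J_c(F)=\frac4\pi\re\int_{\Gamma_c}\ell\,d\log F-2\theta_F(s_c).
\]

\begin{lemma}\label{sum}
Suppose that $\Delta x\ge c\Delta t$ and that $F=F_{P,P'}$ has no zero on $\Gamma_c$.
\begin{itemize}
\item[(i)] If $\Delta t\ge0$, then $J_c(F)\ge0$.
\item[(ii)] If $\Delta t\le0$, then $J_c(F)\le\Delta m$.
\end{itemize}
Moreover, for any points $P,P'$,
\begin{equation}\label{half}
0\le J_c(\mu_{11}(P'))\le m(P'),\qquad0\le J_c(\mu_{22}(P))\le\|w\|_2^2-m(P),
\end{equation}
provided these functions have no zero on $\Gamma_c$.
\end{lemma}

\begin{proof}
(i) By \eqref{vel}, property (d) holds on and below $\Gamma_c$. Apply the residue theorem to $\ell\,d\log F$ in the part of the half-strip below $\Gamma_c$, indenting at boundary zeros, and take real parts. The form is regular at $0$ by (c). It is purely imaginary along the gap, and $\ell$ is real on the lower edge. After an integration by parts,
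\[
J_c(F)=8\sum_{\rm int}\im\ell+4\sum_{\rm gap}\im\ell-\frac4\pi\int_0^\infty\ell'\log|F|\,ds-2\theta_F(s_c).
\]
The sums run over the zeros inside the region and on its part of the gap. The integral is nonpositive by (b). Each gap zero contributes at least $2\pi$ to the second sum, and changes $2\theta_F$ by at most $2\pi$. So $J_c(F)\ge0$.

(ii) Now (d) holds on and above $\Gamma_c$. Let $F$ have $N_1$ zeros inside this region and $N_0$ zeros on its part of the gap. Use the weight $\tilde\ell=\ell-i\pi/2$. It is real on the upper edge and has a triple zero at $i\pi/2$, where $F'/F$ has at most a double pole. The residue theorem and (b) give
\begin{equation}\label{up1}
\frac4\pi\re\int_{\Gamma_c}\tilde\ell\,d\log F\le-8\sum_{\rm int}\im\tilde\ell-4\sum_{\rm gap}\im\tilde\ell\le4\pi N_1 .
\end{equation}

Continue $\theta_F$ from the upper edge to the gap along a small quarter circle around $i\pi/2$. Call the resulting value $\theta_1$, and let $\theta_0$ be the value of $\theta_F$ at the same point. We claim that $\theta_1\le\theta_0$.

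Write
\[
F=\frac{e^{i\Delta\Omega}F_0}{1-\epsilon^2},\qquad F_0=(Te_-)_1-\epsilon(Te_-)_2 .
\]
The function $F_0$ is holomorphic at $i\pi/2$, and $(Te_-)_1\ne0$ there. The quarter circle is clockwise, so $\arg F_0$ increases along it by at most $o(1)$. Evaluating \eqref{true} at $P'$ gives
\[
\theta_F=\re\Delta\Omega-\Arg(1-\epsilon^2)+\arg(Te_-)_1+\Arg\frac{F_0}{(Te_-)_1}.
\]
The first three terms continue along the quarter circle, and the last changes by at most $\pi$ between its endpoints. Hence $\theta_1-\theta_0\le\pi+o(1)$. As this difference is a multiple of $2\pi$, the claim follows.

Let $W$ be the variation of $\arg F$ along $\Gamma_c$. The argument principle gives
\[
W+\theta_1+\tfrac12\Delta m-\pi N_0=2\pi N_1 .
\]
Since $\frac4\pi\re\int_{\Gamma_c}(\ell-\tilde\ell)\,d\log F=-2W$, it follows from \eqref{up1} that
\[
J_c(F)\le\Delta m-2\pi N_0+2\big(\theta_0-\theta_F(s_c)\big)\le\Delta m .
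\]

For \eqref{half}, apply (i) and (ii) with $\Delta t=0$, and send one endpoint to infinity. The functional $J_c$ passes to the limit, because \eqref{asy} is uniform in $x$.
\end{proof}

Suppose that $a$, $\mu_{11}(P')$ and $\mu_{22}(P)$ have no zeros on $\Gamma_c$, and that $|\varrho|<1$ there. Consider, at $s_c$,
\[
\theta_a+\theta_F-\theta_{\mu_{11}(P')}-\theta_{\mu_{22}(P)}.
\]
By \eqref{pl} this is a multiple of $2\pi$, since $\varrho$ is real in the gap. By \eqref{true} it is a signed sum of four numbers in $(-\pi/2,\pi/2)$. So it vanishes, and
\begin{equation}\label{add}
J_c(F)=J_c(\mu_{11}(P'))+J_c(\mu_{22}(P))-J_c(a)+\frac4\pi\re\int_{\Gamma_c}\ell\,d\log(1-\varrho).
\end{equation}

\begin{proof}[Proof of Proposition \ref{decay}]
Let $t_n\to\infty$. Choose smooth solutions $q_n$ with
\[
\|q_n(0)-q_0\|_2+\|q_n(t_n)-q(t_n)\|_2\to0 .
\]
It suffices to show that $m_n(t_n,c_2t_n)-m_n(t_n,c_1t_n)\to0$ along a subsequence.

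Fix $\eta>0$ so that $[c_1-2\eta,c_2+2\eta]\subset(1,3)$ contains no velocity of an eigenvalue of $q_0$. By Lemmas \ref{jost} and \ref{high}, the same holds for $q_n$ when $n$ is large. We use two pairs of points:
\begin{align*}
\text{slow:}\quad&P=(0,\eta t_n),&&P'=(t_n,c_1t_n);\\
\text{fast:}\quad&P=(t_n,c_2t_n),&&P'=(0,-\eta t_n).
\end{align*}

The four functions $\mu_{11}(P')$, $\mu_{22}(P)$ of $s$ form normal families. On each sub-strip they are bounded below for large $\re s$, uniformly in $n$, by Proposition \ref{equi} and Lemma \ref{high}. Pass to a subsequence along which they converge. The limits have finitely many zeros in a sub-strip. So we can choose $c\in(c_1-2\eta,c_1-\eta)$ and $c'\in(c_2+\eta,c_2+2\eta)$ such that the four functions are bounded below on $\Gamma_c\cup\Gamma_{c'}$ for large $n$.

For the slow pair $\Delta x-c\Delta t\gtrsim t_n$, and for the fast pair $\Delta x-c'\Delta t\gtrsim t_n$. In both cases $\Delta\Theta=o(t_n)$ by Lemma \ref{sublin}. By \eqref{vel}, on the respective curves,
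\[
|\varrho|\le C\exp(-t_ne^{2\re s}/C).
\]
After an integration by parts, the last term of \eqref{add} is therefore $o(1)$.

For the slow pair, Lemma \ref{sum}(i), \eqref{half} and \eqref{add} give
\[
0\le J_c(F)\le m_n(t_n,c_1t_n)+\int_{\eta t_n}^\infty|w_n(0)|^2-J_c(a_n)+o(1).
\]
For the fast pair, Lemma \ref{sum}(ii), \eqref{half} and \eqref{add} give
\[
-J_{c'}(a_n)-o(1)\le J_{c'}(F)\le\int_{-\infty}^{-\eta t_n}|w_n(0)|^2-m_n(t_n,c_2t_n).
\]
The two integrals tend to zero. Since $a_n$ has no zeros between $\Gamma_c$ and $\Gamma_{c'}$ and is real in the gap, Cauchy's theorem and \eqref{asy} give $J_c(a_n)=J_{c'}(a_n)$. Hence
\[
0\le m_n(t_n,c_2t_n)-m_n(t_n,c_1t_n)\le o(1).\qedhere
\]
\end{proof}

\section{Proof of the stability theorems}\label{S7}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\delta=\|q(0)-p\|_2$. Removing $s_1,\dots,s_N$ from $p$, in this order, leads to the constant $1$. By Lemma \ref{lip}(ii), for small $\delta$ we can remove nearby eigenvalues $s_j'=s_j+O(\delta)$ from $q(0)$ in the same order. The result is within $C\delta$ of $1$.

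By Lemma \ref{evol} we obtain solutions $r_0=q,r_1,\dots,r_N$ with
\[
r_{j-1}(t)=\B(r_j(t);s_j',y_j(t),\omega_j(t)).
\]
By Theorem \ref{T1}, $\|r_N(t)-1\|_2\le C\delta$ for all $t$.

Define $p_N(t)=1$ and $p_{j-1}(t)=\B(p_j(t);s_j,y_j(t),\omega_j(t))$. Then $p_j(t)\in\M(s_{j+1},\dots,s_N)$. These sets are bounded, and on them
\[
a(s_j)=b_{s_{j+1}}(s_j)\cdots b_{s_N}(s_j)\ne0 .
\]
So Lemma \ref{lip}(i) applies uniformly in $t$. By downward induction, $\|r_j(t)-p_j(t)\|_2\le C\delta$ for every $j$. The case $j=0$ is the theorem.
\end{proof}

Taking $\delta=0$ shows that $\M$ is invariant under the flow.

\begin{proof}[Proof of Theorem \ref{T3}]
Finiteness was noted at the start of Section \ref{S6}. Remove $s_1,\dots,s_N$. Lemma \ref{evol} gives solutions $r_0=q,r_1,\dots,r_N$ as above, with $y_j(t)=v(s_j)t+o(t)$. By Lemma \ref{lip}(iii), $r_N$ has no eigenvalue with velocity in $[c_1,c_2]$. So $\|r_N(t)-1\|_{L^2(I_t)}\to0$ by Proposition \ref{decay}.

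We construct, for large $t$ and by downward induction, potentials $r_j^\flat(t)$ and $p_j(t)\in\M(s_{j+1},\dots,s_N)$ such that
\[
r_j^\flat(t)=r_j(t)\ \text{ on }I_t,\qquad\|r_j^\flat(t)-p_j(t)\|_2\to0 .
\]
Start with $r_N^\flat=1+(r_N-1)1_{I_t}$ and $p_N=1$.

Let $\chi$ be the solution \eqref{chi} that produces $r_{j-1}$ from $r_j$. Let $\chi^\flat$ be the solution of the $x$-equation for $r_j^\flat$ that equals $\chi$ on $I_t$. The matrices $\mu^{\pm1}$ of both potentials at $s_j$ are bounded uniformly for large $t$. Hence
\[
|\chi(x)|\asymp e^{|\im(\varphi(x)-\varphi(y_j))|}.
\]
For a large fixed $R$, the interval $[y_j-R,y_j+R]$ lies in $I_t$ when $t$ is large. At both of its endpoints $|\chi^\flat|$ is much larger than at $y_j$. So, in the expansion of $\chi^\flat$ in the Jost solutions of $r_j^\flat$, neither term dominates on the whole interval. Thus $\chi^\flat$ is a multiple of a solution \eqref{chi} with parameters $y_j^\flat=y_j+O(1)$ and $\omega_j^\flat$.

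Put
\[
r_{j-1}^\flat=\B(r_j^\flat;s_j,y_j^\flat,\omega_j^\flat),\qquad p_{j-1}=\B(p_j;s_j,y_j^\flat,\omega_j^\flat).
\]
The B\"acklund formulas are pointwise, so $r_{j-1}^\flat=r_{j-1}$ on $I_t$. Lemma \ref{lip}(i) gives $\|r_{j-1}^\flat-p_{j-1}\|_2\to0$. This completes the induction, and $p(t)=p_0(t)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
We have $\rho_\kappa(q(0)-1)\le\rho_\kappa(p-1)+\delta$. So for small $\delta$, Lemma \ref{high} excludes eigenvalues of $q(0)$ with velocity in $[c_1,c_2]$ and $\re s$ larger than a fixed constant. On the remaining compact set, $a(\cdot;q(0))=b_{s_1}\cdots b_{s_N}+O(\delta)$ by Lemma \ref{jost}. By Rouch\'e's theorem, the eigenvalues there are exactly $N$ simple ones $s_j'=s_j+O(\delta)$. Now apply Theorem \ref{T3}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BP} H. Bahouri and G. Perelman, Global well-posedness for the derivative nonlinear Schr\"odinger equation, Invent. Math. 229 (2022).
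\bibitem{BP2} H. Bahouri and G. Perelman, Global well-posedness for the derivative nonlinear Schr\"odinger equation on the circle, arXiv:2609.10005.
\bibitem{Be} C. Bennewitz, A proof of the local Borg--Marchenko theorem, Comm. Math. Phys. 218 (2001).
\bibitem{CL} X.-J. Chen and W. K. Lam, Inverse scattering transform for the derivative nonlinear Schr\"odinger equation with nonvanishing boundary conditions, Phys. Rev. E 69 (2004).
\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume and M. Vi\c san, Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$, J. Eur. Math. Soc. (2026); arXiv:2204.12548.
\bibitem{HKV} B. Harrop-Griffiths, R. Killip and M. Vi\c san, Large-data equicontinuity for the derivative NLS, Int. Math. Res. Not. (2023).
\bibitem{Im} K. Imai, Generalization of the Kaup--Newell inverse scattering formulation and Darboux transformation, J. Phys. Soc. Japan 68 (1999).
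\bibitem{JLPS} R. Jenkins, J. Liu, P. Perry and C. Sulem, Soliton resolution for the derivative nonlinear Schr\"odinger equation, Comm. Math. Phys. 363 (2018).
\bibitem{KN} D. J. Kaup and A. C. Newell, An exact solution for a derivative nonlinear Schr\"odinger equation, J. Math. Phys. 19 (1978).
\bibitem{KI} T. Kawata and H. Inoue, Exact solutions of the derivative nonlinear Schr\"odinger equation under the nonvanishing conditions, J. Phys. Soc. Japan 44 (1978).
\bibitem{KS} R. Killip and B. Simon, Sum rules for Jacobi matrices and their applications to spectral theory, Ann. of Math. 158 (2003).
\bibitem{KT} H. Koch and D. Tataru, Multisolitons for the cubic NLS in 1-d and their stability, Publ. Math. IH\'ES 139 (2024).
\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu and S. Zhang, Global flows for the cubic nonlinear Schr\"odinger equation without decay assumptions, arXiv:2609.23324.
\bibitem{LW} S. Le Coz and Y. Wu, Stability of multisolitons for the derivative nonlinear Schr\"odinger equation, Int. Math. Res. Not. (2018).
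\bibitem{MV} F. Merle and L. Vega, $L^2$ stability of solitons for KdV equation, Int. Math. Res. Not. (2003).
\bibitem{MP} T. Mizumachi and D. Pelinovsky, B\"acklund transformation and $L^2$-stability of NLS solitons, Int. Math. Res. Not. (2012).
\bibitem{Mj} E. Mj{\o}lhus, Nonlinear Alfv\'en waves and the DNLS equation: oblique aspects, Phys. Scr. 40 (1989).
\bibitem{Tin} Phan Van Tin, On the Cauchy problem for a derivative nonlinear Schr\"odinger equation with nonvanishing boundary conditions, Evol. Equ. Control Theory 11 (2022).
\bibitem{SWY} J. Shen, Y. Wu and C. Yang, Orbital stability of solitary wave solutions of the derivative nonlinear Schr\"odinger equation in the endpoint case, arXiv:2610.15507.
\bibitem{TF} M. Tsutsumi and I. Fukuda, On solutions of the derivative nonlinear Schr\"odinger equation. Existence and uniqueness theorem, Funkcial. Ekvac. 23 (1980).
\bibitem{XHW} S. Xu, J. He and L. Wang, The Darboux transformation of the derivative nonlinear Schr\"odinger equation, J. Phys. A 44 (2011).
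\bibitem{YF} Y. Yang and E. Fan, Long-time asymptotic behavior for the derivative Schr\"odinger equation with finite density type initial data, Chinese Ann. Math. Ser. B 43 (2022).
\bibitem{YFL} Y. Yang, E. Fan and Y. Liu, Orbital stability of a soliton solution for the derivative nonlinear Schr\"odinger equation in the $L^2$ space, Math. Z. 310 (2025), Article 21; arXiv:2402.16222.
\end{thebibliography}

\end{document}
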